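# The vortex filament conjecture for the three-dimensional Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a smooth closed curve move by the binormal flow and remain embedded on a compact time interval. We construct smooth, finite-energy, unforced Euler flows in $\mathbb R^3$ whose vorticity is supported in a tube of radius $O(\varepsilon)$ and converges to the given moving curve on the whole interval. No symmetry, smallness or analyticity is assumed. The construction also applies to the Navier–Stokes equations with viscosity polynomially small in $\varepsilon$.

## 1. Introduction

Da Rios predicted in 1906 that a vortex tube of radius $\varepsilon$ and circulation $\Gamma$ moves, on the time scale $4\pi/(\Gamma|\log\varepsilon|)$, by the binormal flow
$$\partial_t\gamma_0=\partial_s\gamma_0\times\partial_s^2\gamma_0,\qquad |\partial_s\gamma_0|=1.\tag{1}$$
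The *vortex filament conjecture*, as formulated in [7], asks for true Euler solutions whose vorticity converges on this time scale to the tangent measure of a given solution of (1).

**Previous results.** For Euler the conjecture is known for symmetric curves: lines, circles [11] and helices [7]. Jerrard and Seis [15] derived (1) for general curves, assuming that the vorticity stays concentrated. Weak solutions issuing from a circular filament are constructed in [14].

For Navier–Stokes, Bedrossian, Germain and Harrop-Griffiths [2] treat general filaments for times too short to see (1). Gallay and Šverák [13] treat axisymmetric rings at high Reynolds number. Fontelos and Vega [10], and later Fontelos, Ispizua and Vega, obtain a Lamb–Oseen vortex around a binormal flow when $\Gamma/\nu$ and $\nu t$ are small.

The Gross–Pitaevskii analogue was recently proved by del Pino, Juneman, Musso and Wei [8]. That paper and the survey [5] list the general Euler problem as open.

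Put $\ell=|\log\varepsilon|$ and $\mathbb T=\mathbb R/2\pi\mathbb Z$. For a closed curve $\gamma$, let $L$ be its length, $\mathbf t$ its unit tangent, $\mathbf k$ its curvature vector, and $\mathbf b=\mathbf t\times\mathbf k$. Rosenhead's regularized Biot–Savart integral is
$$\mathcal R_r[\gamma](s)=\oint\frac{\gamma_s(s')\times(\gamma(s)-\gamma(s'))}{(|\gamma(s)-\gamma(s')|^2+r^2)^{3/2}}\,ds'.$$

**Theorem.** *Let $\gamma_0:[0,T]\times\mathbb T\to\mathbb R^3$ be a smooth solution of (1), embedded for every $t$, and let $\Gamma>0$. There is $m_0$ with the following property. For all small $\varepsilon$ and all $0\le\nu\le\varepsilon^{m_0}$ there are a solution $u\in C([0,4\pi T/(\Gamma\ell)];H^\infty(\mathbb R^3))$ of*
$$\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad \operatorname{div}u=0,$$
*and curves $\gamma(t,\cdot)$ with $\|\gamma-\gamma_0\|_{C^k}\le C_k/\ell$ for every $k$, such that the following hold at the physical time $4\pi t/(\Gamma\ell)$, uniformly in $t\in[0,T]$. Here $\omega=\operatorname{curl}u$ and $\eta>0$ is arbitrary.*

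1. *If $\nu=0$, then $\omega$ is supported in $\{\varepsilon/2<\operatorname{dist}(x,\gamma(t))<2\varepsilon\}$. If $\nu>0$, its $L^1$ norm outside this set is at most $e^{-1/\varepsilon}$.*
2. *$\int|\omega|\,dx\to2\pi\Gamma$, and for every vector field $f$,*
$$\Big|\int\omega\cdot f\,dx-\Gamma\oint_{\gamma(t)}f\cdot d\gamma\Big|\le C_\eta\varepsilon^{1-\eta}\|f\|_{C^1}.$$
3. *$\frac12\int|u|^2dx=(1+o(1))\,\Gamma^2L\ell/4\pi$.*
4. *Up to a tangential term, $\gamma_t=\ell^{-1}(\mathcal R_{a_0}[\gamma]+\frac12\mathbf b)+O(\varepsilon^{1-\eta})$, where $a_0=\varepsilon(2\pi/L)^{1/2}$.*

In particular $\omega\rightharpoonup\Gamma\,\mathbf t\,\delta_{\gamma_0(t)}$, which is the conjecture for smooth closed embedded curves. The length $2\pi$ is only a normalization.

Like the conjecture, this is an existence statement, and no stability is claimed. The data are specially prepared: the core is hollow and finely structured, and $\|\omega\|_\infty$ is a large power of $1/\varepsilon$. The Navier–Stokes problem with Dirac initial vorticity at large $\Gamma/\nu$ is not covered.

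**Strategy.** Sections 3–4 construct a thin layer of vorticity around the curve that solves Euler up to $O(\varepsilon^\infty)$. This is not enough. Curved vortices can be violently unstable [12], and errors may grow like $\exp(\varepsilon^{-C})$.

We therefore make the error smaller still. We add to the layer a shear flow with tiny amplitude and very large shear rate (§5). Finer waves on this shear transfer momentum in short pulses, at times fixed by the initial data (§6). Their Reynolds stress acts as a control that cancels the error without solving the unstable linearized equation (§7). Iteration gives an error $\exp(-\varepsilon^{-C'})$ with $C'>C$, and the elementary energy estimate finishes the proof (§§8–9).

Several ingredients are borrowed. The pulses are those of Orr [18], described by geometric optics [16]. Cancelling errors by Reynolds stresses comes from convex integration [6], where temporal correctors are also used [3, 4]. Waves on a parent shear appear in blow-up constructions such as [1]. Foliated vortex layers are used for analytic sheets in [9].

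## 2. Asymptotic calculus

Rescale time and velocity so that the time interval is $[0,T]$ and the circulation is $2\pi\mu$, where $\mu=2/\ell$. Equation (1) is well posed for smooth closed curves [19]. Hence $\gamma_0$ extends as an embedded solution to $I_2$ for some $t_0>0$, where $I_j=[-jt_0,T]$.

Let $\mathcal S^b$ be the set of families $f=(f_\varepsilon)$ of smooth functions on a fixed compact domain such that
$$\|f_\varepsilon\|_{C^k}=O(\varepsilon^{b-\eta})\quad\text{for all }k\text{ and all }\eta>0.$$
Time derivatives are included. Families in $\bigcap_b\mathcal S^b$ are *negligible*. **In §§3–5 equations are solved modulo negligible families.** In §§3–4, $O(1)$ and $O(1/\ell)$ denote bounds in every $C^k$.

A series of terms $f_n\in\mathcal S^{b_n}$ with $b_n\to\infty$ has a sum: add the first $n(\varepsilon)$ terms, with $n(\varepsilon)\to\infty$ slowly. Thus any iteration that gains a fixed power of $\varepsilon$ per step converges, even if it loses derivatives.

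A map $F$ is *regular* at $z_0$ if
$$F(z_0+v)=\sum_nF_n[v,\dots,v]\qquad(v\in\mathcal S^b,\ b>0),$$
where $F_n$ is multilinear for each $\varepsilon$ and maps $(\mathcal S^0)^n$ to $\mathcal S^0$. We use three facts.

**(R1)** Regularity is preserved by differentiation, by composition with smooth functions on a fixed compact range, and by integration of uniformly regular maps against measures of mass $O(\ell^C)$. It is also preserved by Neumann series that gain a power of $\varepsilon$. This follows from Taylor's formula.

**(R2)** If $\varepsilon^cF$ is regular for some $c$ and $F$ takes values in $\mathcal S^b$, then $\varepsilon^{-b}F$ is regular. Indeed, evaluate $F$ at $z_0+j\varepsilon^\eta v$ for $j=0,\dots,n$ with $n$ large, invert the Vandermonde matrix, and let $\eta\to0$. So remainder estimates may be differentiated.

**(R3)** Let $F$ be regular, and let $F_1$ have a right inverse that loses a factor $\varepsilon^{-c}$, $c\ge0$. If $F(z_0)\in\mathcal S^b$ with $b>2c$, then $F$ has a zero in $z_0+\mathcal S^{b-c}$. The linearization there has a right inverse with the same loss. The usual contraction and Neumann series gain $\varepsilon^{b-2c}$ per step.

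A family on $I_j$, $j=1,2$, is *causal* if it vanishes for $t\le-(j-\frac12)t_0$. Seeley's linear extension operator extends families on $I_0$ to causal families on $I_1$ and preserves each $\mathcal S^b$.

## 3. A vortex sheet around the curve

### 3.1 The centre line

Taylor's formula gives
$$\mathcal R_r[\gamma]=\int_{-\pi}^{\pi}\frac{\sigma^2\,\gamma_s(s+\sigma)\times\int_0^1x\,\gamma_{ss}(s+x\sigma)\,dx}{\big(\sigma^2|\int_0^1\gamma_s(s+x\sigma)\,dx|^2+r^2\big)^{3/2}}\,d\sigma.\tag{2}$$
For $\gamma$ near $\gamma_0$, the average in the denominator is bounded away from zero. Freezing the smooth factors at $\sigma=0$ gives, for $r<r'<1$,
$$\mathcal R_r=\log(1/r)\,\mathbf b+O(1),\qquad \mathcal R_r-\mathcal R_{r'}=\log(r'/r)\,\mathbf b+O(r').\tag{3}$$
Fix a small $\eta_0>0$ and put $\varepsilon_1=\varepsilon^{\eta_0}$. Define
$$W[\gamma]=\ell^{-1}\Big(\mathcal R_{\varepsilon_1}[\gamma]+\big(\log(\varepsilon_1/a_0)+\tfrac12\big)\mathbf b\Big).$$

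Choose a positively oriented orthonormal normal frame $(e_1,e_2)$ along $\gamma_0$ with self-linking number zero. Define tubular coordinates with Jacobian one by
$$\Psi_t(s,\zeta)=\gamma_0+z_1e_1+z_2e_2,\qquad \zeta_1=\int_0^{z_1}\big(1-\mathbf k\cdot(ze_1+z_2e_2)\big)dz,\quad\zeta_2=z_2.$$
The field $\partial_t\Psi_t\circ\Psi_t^{-1}$ is divergence free on a solid torus, so it equals $\operatorname{curl}\mathbf A$ for some $\mathbf A$.

Write $\gamma=\Psi_t(s,\zeta(t,s))$. Pairing the equation $\gamma_s\times(\gamma_t-W)=0$ with $\partial_\zeta\Psi_t$ turns it into
$$J\zeta_t=\mathcal N(t,\zeta).\tag{4}$$
Here $J$ is rotation by $\pi/2$, and $\mathcal N$ is the $L^2$ gradient of
$$f(L)+\frac1{2\ell}\oint\!\!\oint\frac{d\gamma\cdot d\gamma'}{(|\gamma-\gamma'|^2+\varepsilon_1^2)^{1/2}}-\oint\mathbf A\cdot d\gamma,\tag{5}$$
with $f'(L)=\ell^{-1}(\log(\varepsilon_1/a_0)+\frac12)=1-\eta_0+O(1/\ell)$.

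**Lemma 1.** *For small $\eta_0$, equation (4) has a solution $\zeta_*=O(1/\ell)$ on $I_2$. Its linearization has a right inverse that preserves each $\mathcal S^b$ and preserves vanishing on initial time intervals.*

*Proof.* After division by $\ell$, the nonlocal terms in (2) and (5) are integrals, with total mass $O(\eta_0)$, of uniformly smooth expressions in averaged translates of derivatives of $\gamma$. In (2) the dependence on $\gamma_{ss}$ is linear, and (5) involves only $\gamma_s$. For small $\|\zeta\|_{H^3}$ this gives three facts, uniformly in $\varepsilon$.

* For $k\ge1$, the map $\mathcal N:H^{k+2}\to H^k$ and all its derivatives in $(t,\zeta)$ are bounded on bounded sets. Also $\mathcal N(t,0)=O(1/\ell)$, by (1) and (3).
* $\mathcal H=D_\zeta\mathcal N$ is symmetric. It and its derivative in $(t,\zeta)\in\mathbb R\times H^3$ are bounded from $H^1$ to $H^{-1}$. The length term dominates, so $(\mathcal Hv,v)\ge\frac12\|v\|_{H^1}^2-C\|v\|_{L^2}^2$.
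* At $\zeta=0$, $\mathcal H+\partial_s^2$ is a first-order operator plus an operator of norm $O(\eta_0)$ from $H^2$ to $L^2$. Its commutators with $\partial_s$ have order two.

Let $\Pi$ project onto frequencies at most $1/\varepsilon$. The third fact gives, for $v=\Pi v$,
$$\|v\|_{H^{k+2}}\le C_k\big(\|\Pi\mathcal H|_{\zeta=0}v\|_{H^k}+\|v\|_{L^2}\big).\tag{6}$$
Solve the ODE $J\zeta_t=\Pi\mathcal N$ with zero initial data. Fix $k\ge2$, and put
$$\zeta^{(j)}=\partial_t^j\zeta,\qquad \mathcal Z=\sum_{j\le k}\|\zeta^{(j)}\|_{H^{2(k-j)+1}}.$$
Differentiate the ODE $j<k$ times, apply (6), and interpolate the lower-order terms. While $\mathcal Z$ is small, this gives
$$\mathcal Z^2\le C(\mathcal Y+\ell^{-2}),\qquad \mathcal Y=(\mathcal H\zeta^{(k)},\zeta^{(k)})+C\sum_{j\le k}\|\zeta^{(j)}\|_{L^2}^2.$$
Moreover $J\partial_t\zeta^{(k)}=\Pi(\mathcal H\zeta^{(k)}+r_k)$. The term $r_k$ involves only $\zeta^{(j)}$ with $j<k$, so $\|r_k\|_{H^1}\le C(\mathcal Z+1/\ell)$.

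Since $J$ is skew, the term quadratic in $\Pi\mathcal H\zeta^{(k)}$ cancels in $\dot{\mathcal Y}$. Hence $\dot{\mathcal Y}\le C(\mathcal Y+\ell^{-2})$. Initially $\mathcal Z=O(1/\ell)$, so continuity and Gronwall's lemma give $\mathcal Z\le C_k/\ell$ on $I_2$ for small $\varepsilon$.

As $k$ is arbitrary, $(1-\Pi)\mathcal N$ is negligible. The same estimates apply to the projected linearized equation with a source and zero initial data. ∎

### 3.2 The potential flows

Let $\zeta-\zeta_*$ and $h(t,y)$, where $y=(\theta,s)\in\mathbb T^2$, lie in $\mathcal S^b$ for some $b>0$. Transfer the frame to $\gamma$ by projection and orthonormalization. Put $e_r=\cos\theta\,e_1+\sin\theta\,e_2$ and $e_\theta=\mathbf t\times e_r$. Consider the torus
$$Y=\gamma+(a+a^2h)e_r,$$
where $a(t)=a_0(1+\mathcal S^1)$ is chosen so that the enclosed volume is $2\pi^2\varepsilon^2$. Its normal is $\mathbf n=e_r-ah_\theta e_\theta+\mathcal S^2$.

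For any moving torus $Y$ with metric $g$, and any possibly multivalued function $\phi$ on it, define
$$V=g^{-1}(d_y\phi-Y_t\cdot d_yY),\qquad D=\partial_t+V\cdot\nabla_y,$$
$$\mathcal B[\phi]=\phi_t+\tfrac12|V|_g^2-\tfrac12|Y_t|^2.$$
Thus $DY$ is the velocity with tangential potential $\phi$ and the same normal component as $Y_t$. For a potential flow, $-\mathcal B$ is the pressure.

Let $u^-$ and $u^+$ be the interior and exterior potential flows with normal velocity $Y_t\cdot\mathbf n$. The interior flow has a single-valued potential. The exterior flow decays and has circulation $2\pi\mu$. Let $\phi^\pm$ be the boundary potentials, normalized so that their periodic parts have mean zero. Put $\mathcal P=\mathcal B[\phi^+]-\mathcal B[\phi^-]$.

**Lemma 2.** *The potentials are regular functions of $(\zeta,h)$, and*
$$\phi^-=\gamma_t\cdot(Y-\gamma)+\phi_0^-(t,s)+\mathcal S^3,\qquad\phi^+=\mu\theta+\phi_0^+(t,s)+\mathcal S^1,\tag{7}$$
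*with $\phi_0^\pm=O(1/\ell)$. Moreover*
$$\frac a\mu\mathcal P-\frac\mu{2a}=\mu(|\partial_\theta|-1)h-2\Big(\gamma_t-\ell^{-1}\big(\mathcal R_a+\tfrac12\mathbf b\big)\Big)\cdot e_\theta+\mathcal S^1.\tag{8}$$

*Proof. Interior.* Map the cross-sections to the unit disc, extending $h$ with a radial cutoff. Seek the potential as
$$\gamma_t(s)\cdot(x-\gamma(s))+\psi_0(t,s)+a^2\psi_1,$$
with $\psi_1$ of mean zero on each disc. Up to coefficients and sources in $\mathcal S^1$, the Neumann problem becomes
$$(|\gamma_s|^{-1}\partial_s)^2\psi_0+\Delta_{\rm disc}\psi_1=\mathbf k\cdot\gamma_t,\qquad\partial_r\psi_1|_{r=1}=\dot a/a.$$
Add an unknown function of $t$ to the first right side. The model problem is then solvable for arbitrary data: integrate over the disc to find that function and $\psi_0$, then solve for $\psi_1$. A Neumann series solves the full problem. The added function is negligible, by the divergence theorem and conservation of volume.

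To leading order $\psi_1$ is radial, and the second arclength derivative of $\psi_0$ is $\mathbf k\cdot\gamma_t-2\dot a/a=O(1/\ell)$. This proves the first formula in (7).

*Exterior.* Write $u^+=u_\gamma+\nabla\mathsf S\varsigma$. Here $u_\gamma$ is the Biot–Savart field of the line vortex, and $\mathsf S$ is the single-layer potential on $Y$.

At $x=\gamma+re_r$, with arclength increment $\sigma$, we have
$$|x-\gamma'|^2=r^2+|\gamma-\gamma'|^2-r\sigma^2\,\mathbf k\cdot e_r+O(r|\sigma|^3).$$
Expand the Biot–Savart integral, drop the term odd in $\sigma$, and use $\mathbf k\cdot e_r=\mathbf b\cdot e_\theta$. This gives
$$u_\gamma\circ Y=\Big(\frac\mu a-\mu h+\ell^{-1}\mathbf b\cdot e_\theta\Big)e_\theta+\ell^{-1}\mathcal R_a+\mathcal S^1.\tag{9}$$

For $Y'=Y(\theta+\theta',s+\sigma)$, Taylor's formula gives
$$|Y-Y'|^2=\big(|\gamma-\gamma'|^2+4a^2\sin^2\tfrac{\theta'}2\big)(1+\mathcal S^1),$$
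$$\mathbf n\cdot(Y-Y')=a(1-\cos\theta')+(\sigma^2+\varepsilon^2\theta'^2)\,\mathcal S^0.$$
These hold uniformly in the increments, with derivatives taken at fixed increments. The layer operators are therefore regular by (R1). Integrating in $\sigma$ leaves the planar operators on a circle:
$$-\partial_{\mathbf n}\mathsf S\varsigma=\tfrac12\varsigma+\tfrac1{4\pi}\textstyle\int\varsigma\,d\theta+\mathcal S^1,\qquad a^{-1}\partial_\theta\mathsf S\varsigma=\tfrac12\partial_\theta|\partial_\theta|^{-1}\varsigma+\mathcal S^1,$$
and $\mathsf S\varsigma\in\mathcal S^1$, for $\varsigma\in\mathcal S^0$. For the second formula, first subtract the $\theta$-independent kernel $(4\pi)^{-1}(|\gamma-\gamma'|^2+a^2)^{-1/2}$. The errors are bounded by $C\iint\varepsilon(\sigma^2+\varepsilon^2\theta'^2)^{-1/2}d\sigma\,d\theta'=O(\varepsilon\ell)$.

Put $\mathbf q=\gamma_t-\ell^{-1}\mathcal R_a$. The boundary condition reads
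$$\partial_{\mathbf n}\mathsf S\varsigma=\mathbf q\cdot e_r+\mu h_\theta+\mathcal S^1.$$
A Neumann series solves it, and gives $a^{-1}\partial_\theta\mathsf S\varsigma=-\mathbf q\cdot e_\theta+\mu|\partial_\theta|h+\mathcal S^1$. Hence
$$(u^+-Y_t)\cdot\frac{Y_\theta}{|Y_\theta|}=\frac\mu a+\mu(|\partial_\theta|-1)h-(2\mathbf q-\ell^{-1}\mathbf b)\cdot e_\theta+\mathcal S^1.$$
Formula (9) also gives $u^+\cdot Y_s=\mu\,\partial_se_1\cdot e_2+\ell^{-1}\mathcal R_a\cdot\gamma_s+\mathcal S^1$. With (3) and the choice of framing, this proves the second formula in (7). Finally, $\mathcal P$ is half the square of the last display, up to $\mathcal S^0$. This proves (8). ∎

The exterior construction also applies when $h$ is varied with $a$ held fixed.

**Proposition 3.** *There are $\zeta\in\zeta_*+\mathcal S^{\eta_0}$ and $h\in\mathcal S^{\eta_0}$ with $\mathcal P=\mu^2/2a^2$ on $I_2$. For causal $f$, the linearized equation $\mathcal P'=f$ has a causal solution modulo functions of $t$, with loss of a fixed power of $\varepsilon$.*

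*Proof.* Take $h$ without the modes $e^{\pm i\theta}$. By (3) and (R2), the right side of (8) is
$$\mu(|\partial_\theta|-1)h-2(\gamma_t-W)\cdot e_\theta$$
plus $\varepsilon^{\eta_0}$ times a regular map. On the modes $\pm1$, the linearization is inverted by Lemma 1. On all other modes, $|\partial_\theta|-1$ is invertible. Apply (R3) with $c=0$. The remainder is local in time, so causality is preserved. ∎

## 4. Thickening the sheet

### 4.1 Transport along the sheet

Let $p\in[0,1]$ be a parameter. For functions of $p$, use $Z=(p+\varepsilon^2)\partial_p$ instead of $\partial_p$ in the definition of $\mathcal S^b$. Suppose that
$$\phi=\phi^-+p\chi,\qquad\chi=\mu\theta+\chi_0(t,s,p)+\mathcal S^1,\qquad\chi_0=O(1/\ell).\tag{10}$$
The metric satisfies
$$g_{\theta\theta}=a^2(1+\mathcal S^1),\quad g_{\theta s}=a^2(\partial_se_1\cdot e_2+\mathcal S^1),\quad g_{ss}=|\gamma_s|^2+\mathcal S^1.$$
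Together with (7), this gives
$$D=\partial_t+\varpi(1+\mathcal S^1)\partial_\theta+\big(v(t,s,p)+\mathcal S^1\big)\cdot\nabla_y,\tag{11}$$
where $\varpi=p\mu/a^2$, $v^\theta=O(1)$ and $v^s=O(1/\ell)$.

**Lemma 4.** *For causal $f\in\mathcal S^b$, the equation $Dw=f$ has a unique causal solution in $\bigcup_c\mathcal S^c$. Both $w$ and $\varpi\partial_\theta w$ lie in $\mathcal S^b$.*

*Proof.* First omit the $\mathcal S^1$ terms in (11). The time change $dt'=(\varepsilon/a)^2dt$ makes $\varpi$ independent of time. Then $\varpi\partial_\theta$ commutes with all derivatives in $(t',y)$. The usual transport estimates bound these derivatives of $w$ independently of $\varpi$, and the equation then bounds $\varpi\partial_\theta w$.

Since $|Z^k\varpi|\le C_k(1+\varpi)$, the $Z$-derivatives follow by induction. A Neumann series restores the omitted terms and gives uniqueness. ∎

We now interpolate between $\phi^-$ and $\phi^+$ by potentials with the same tangential pressure gradient. Put $\chi^+=\phi^+-\phi^-$ and $\chi=\chi^++\psi$, and let $D^-$ be the operator associated with $\phi^-$. The equation
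$$\mathcal B[\phi^-+p\chi]=\mathcal B[\phi^-]+p^2\mathcal P\tag{12}$$
follows from
$$D^-\psi+p\,g^{-1}(d\chi^+,d\psi)+\tfrac p2|d\psi|_g^2=-(1-p)D^-\chi^+.$$
The right side is $f_0(t,s,p)+\mathcal S^1$ with $f_0=O(1/\ell)$. Multiply it by a causal cutoff $\varkappa(t)$ on $I_2$ that equals one on $I_1$. The $\theta$-independent part of the equation is
$$\partial_t\psi_0+v^s\partial_s\psi_0+\tfrac p2|\gamma_s|^{-2}(\partial_s\psi_0)^2=\varkappa f_0.$$
The source is small, so characteristics give a causal solution $\psi_0=O(1/\ell)$ on $I_2$.

The remainder $\psi_1=\psi-\psi_0$ must solve $D\psi_1+\frac p2|d\psi_1|_g^2=f_1$, with causal $f_1\in\mathcal S^1$ and $D$ as in (11). Lemma 4 gives a contraction in the class $\psi_1,\varpi\partial_\theta\psi_1\in\mathcal S^1$. Thus (10) and (12) hold on $I_1$, and $\psi=0$ at $p=1$.

Put $A^1=\mu^{-1}\partial_p\phi=\mu^{-1}(\chi+p\partial_p\chi)$. Differentiating (12) in $p$ gives $DA^1=\varpi$. Define $A^2$ by solving $D(A^2-s)=-\varkappa V^s$, so that $DA^2=0$ on $I_1$.

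Up to $\mathcal S^1$, the functions $A^1-\theta=O(1)$ and $A^2-s=O(1/\ell)$ are independent of $\theta$. So $A=(A^1,A^2)$ is a diffeomorphism of $\mathbb T^2$ with uniformly smooth inverse.

Finally let $p=p(\rho)$ be a fixed nondecreasing Gevrey-2 function, equal to $0$ for $\rho\le-1$ and to $1$ for $\rho\ge1$. Interpolation on $(-\infty,\rho]$ gives $|p^{(k)}|\le C_{k,\eta}p^{1-\eta}$. Hence $p'/(p+\varepsilon^2)\in\mathcal S^0$. All the preceding bounds, including Lemma 4, therefore hold with ordinary $\rho$-derivatives.

### 4.2 The layer

For $|\rho|\le7$, consider the tori $Y=Y^-+z(t,y,\rho)e_r$, where $Y^-$ is the torus determined by $(\zeta,h)$. Each carries a potential $\phi$, the corresponding operator $D$, and the velocity $u=DY$.

Prescribe the periods $P(\rho)=(\mu p(\rho),0)$, so that $\phi-P\cdot y$ and $A-y$ are periodic. Consider the following system for $(\zeta,h,z,\phi,A,c)$:
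$$\begin{aligned}
&DA=c(t,\rho),\\
&\partial_\rho z=\delta\,\det\nabla_yA\,/\det(Y_\theta,Y_s,e_r),\qquad z|_{\rho=-7}=0,\\
&\partial_\rho\phi=\partial_\rho P\cdot A+(u\cdot e_r)\,\partial_\rho z,\qquad\phi|_{\rho=\pm7}=\phi^\pm.
\end{aligned}\tag{13}$$
In the last line, $\partial_\rho z$ stands for the right side of the second line, and $\phi^+$ is computed on the outer torus. Section 4.1 solves (13) for $\delta=0$.

**Proposition 5.** *If $\delta$ is a sufficiently high fixed power of $\varepsilon$, then (13) has a solution on $[0,T]$ within $\mathcal S^3$ of the solution for $\delta=0$. Its linearization and its operator $D$ have right inverses that lose a fixed power of $\varepsilon$.*

*Proof.* After multiplying unknowns and equations by fixed powers of $\varepsilon$, the system is regular. By (R3) and Seeley extension, it suffices to solve the linearization at $\delta=0$ for causal sources on $I_1$.

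Denote variations by primes. The variation $z'$ is found by integration, and its contributions are moved into the sources. There remain
$$DA'+V'\cdot\nabla A-c'=f_1,\qquad\partial_\rho\phi'-\mu p_\rho A'^1=f_2,\qquad\phi'|_{\pm7}-(\phi^\pm)'=f_\pm.$$
When the tori coincide, $\partial_\rho\mathcal B[\phi]=D\partial_\rho\phi$ identically. Given the first equation, applying $D$ to the others therefore gives
$$\partial_\rho\mathcal B'=Df_2+\mu p_\rho(f_1^1+c'^1),\qquad\mathcal B'|_{\pm7}=\mathcal B[\phi^\pm]'+Df_\pm.\tag{14}$$
Take $c'=(c'^1(t),0)$. The compatibility condition for (14) is
$$\mathcal P'=Df_--Df_++\int(Df_2+\mu p_\rho f_1^1)\,d\rho+\mu c'^1(t).$$
Proposition 3 solves this for $(\zeta',h',c'^1)$.

Now (14) determines $\mathcal B'$, which equals $D\phi'$ plus known terms. Lemma 4 gives $\phi'$, and then $A'$. The defects in the remaining equations are causal and annihilated by $D$, so they vanish.

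The right inverse of the perturbed $D$ follows from Lemma 4 by extension and a Neumann series. ∎

Fix this $\delta$. Since $\partial_\rho z\asymp\delta/\varepsilon$, the tori foliate a shell. Define $X$ by
$$X\Big(t,\,A(t,y,\rho)-\int_0^tc\,dt',\,\rho\Big)=Y(t,y,\rho).$$
Then $\partial_tX=u\circ X$ and $\det\nabla X=\delta$. The velocity one-form is $d\phi-(\partial_\rho P\cdot A)\,d\rho$. In the coordinates given by $X$, the vorticity is therefore the time-independent form
$$\Omega=d\rho\wedge\sigma_0,\qquad\sigma_0=\mu p_\rho\,dy^1.$$
From now on $y=(y^1,y^2)$ denotes these Lagrangian labels, except where we refer to (13).

Call a family *moderate* if $\|f\|_{C^k}\le C_k\varepsilon^{-C(k+1)}$ for one $C$ and all $k$. The map $X$ is moderate, and its bi-Lipschitz constant is at most $\varepsilon^{-C}$. Put $M_j=\mathbb T^2\times[-j,j]$ and $M=M_6$.

Let $U$ be the Biot–Savart velocity of $X_*\Omega$. Extend $u$ by the two potential flows. Its divergence, its curl minus $X_*\Omega$, and its jumps at $\rho=\pm7$ are negligible. The Newtonian representation of $u-U$ and interpolation show that
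$$e:=U\circ X-\partial_tX\quad\text{is negligible on }M.\tag{15}$$

## 5. Adding a fine shear

Pull all tensors back by $X$. The flat metric $G=\nabla X^T\nabla X$ defines $\nabla$, $\operatorname{div}$ and the dot product, and identifies vectors with one-forms. The derivative $\partial_t$ acts on covariant components at fixed labels.

Put $n=d\rho$. For a one-form $v$, let $v_T$ be its restriction to the tori, and let $v^\rho=v\cdot n$. With $g$ the induced metric,
$$v\cdot w=g^{-1}(v_T,w_T)+v^\rho w^\rho/|n|^2.$$
"Compactly supported" means supported in $M_5$. We write $\mathbb P$ for the Leray projection of $\mathbb R^3$, and $2v\odot w=v\otimes w+w\otimes v$.

Let $\beta_0$ and $b$ be compactly supported, and put $v_0=\mathbb P\beta_0$. For $u=U+v_0+b$, Cartan's formula shows that $\partial_tu+u\cdot\nabla u$ equals, up to a gradient on $\mathbb R^3$, the compactly supported form
$$\begin{aligned}E={}&\partial_t\beta_0+i_{v_0+e}(\Omega+d\beta_0)\\&+\partial_tb+L_eb+i_b\Omega+\nabla_{v_0}b+\nabla_bv_0+\nabla_bb.\end{aligned}\tag{16}$$
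Here $L_e$ is the Lie derivative. Viscosity adds $\nu d^*(\Omega+d\beta_0)-\nu\Delta b$.

Introduce a fast variable $\vartheta=\lambda\rho\in\mathbb T$. On functions of $\vartheta$, $\nabla$ acts as $\nabla+\lambda n\partial_\vartheta$. Brackets $\langle\cdot\rangle$ denote averages in fast variables.

**Proposition 6.** *Let $\tilde P(\rho,\vartheta)\in\mathbb R^2$ have mean zero, be supported in $|\rho|\le4$, and satisfy $|\partial_\rho^i\partial_\vartheta^j\tilde P|\le C_{ij}\varepsilon^{-C(j+1)}$. There are polynomials in $\lambda^{-1}$ with moderate coefficients,*
$$\beta^a=O(\lambda^{-2}),\qquad b^a=\lambda^{-1}B+O(\lambda^{-2}),\qquad\pi^a,$$
*such that $E+d\pi^a$ and $\operatorname{div}b^a$ are $O(\lambda^{-7})$ for $(\beta_0,b)=(\beta^a,b^a)$, modulo negligible coefficients. The forms $\beta^a,b^a,d\pi^a$ are compactly supported, $\beta^a$ is independent of $\vartheta$, and $\langle b^a\rangle=0$. Finally,*
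$$B^\rho=0,\qquad B_T=\tilde P\cdot dy.$$

*Proof.* In (13), replace $P$ by $P+\lambda^{-1}\tilde P$ and $\partial_\rho$ by $\partial_\rho+\lambda\partial_\vartheta$. Solve in formal powers of $\lambda^{-1}$, starting from Proposition 5. The coefficients of order $k$ are found in three steps.

1. The second and third equations at order $k-1$ give the oscillating parts of $z_k$ and $\phi_k$, by integration in $\vartheta$.
2. The first equation at order $k$ gives the oscillating part of $A_k$, by the right inverse of $D$.
3. The averaged system at order $k$ is the linearization of (13) with known sources. Proposition 5 gives the mean parts.

Each coefficient is moderate, and the oscillating parts are supported in $|\rho|\le4$.

At first order the oscillating parts of $z,\phi,A$ are $0$, $\tilde P\cdot A$ and $\mathsf M\tilde P$. Here $\mathsf M$ is the symmetric matrix obtained by solving $D\mathsf M^{ij}=-g^{-1}(dA^i,dA^j)$. The only source in step 3 is $\langle\partial_\vartheta\tilde P\cdot\mathsf M\tilde P\rangle=0$. So the first-order means vanish, and the tori move by $O(\lambda^{-2})$.

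Passing to the coordinates $X$ therefore changes $\lambda\rho$ by $O(\lambda^{-1})$. Taylor's formula expresses the velocity as a formal series $U+v_0+b^a$, where $v_0=O(\lambda^{-2})$ is independent of $\vartheta$ and $b^a$ is as stated. This series is divergence free and satisfies the vorticity equation, by the computation following Proposition 5.

For $|\rho|>4$, the form $v_0$ is closed and has zero periods. Subtracting an exact form gives $\beta^a$, supported in $M_{9/2}$. Apply the argument for (15) to arbitrarily long truncations, with $\lambda$ an arbitrarily high power of $1/\varepsilon$. It shows that the velocity is $U+\mathbb P\beta^a+\mathbb Pb^a$, and that $\mathbb Pb^a=b^a$, up to the truncation error. Hence $v_0=\mathbb P\beta^a$ coefficientwise.

Thus $E$ is formally closed and compactly supported. Integrating its $\rho$-component gives $-\pi^a$; on oscillating terms use the formal inverse of $\partial_\rho+\lambda\partial_\vartheta$. Finally, truncate at order eight. ∎

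Call a family *Gevrey* if, for each fixed $i$,
$$|\partial_t^i\partial^\alpha f|\le\Lambda^{|\alpha|+1}(\alpha!)^2\quad\text{for all }\alpha,$$
where $\Lambda$ is a power of $1/\varepsilon$. Here $\partial^\alpha$ acts on labels and fast variables. The class is closed under products, derivatives, time integrals, and reciprocals or roots of families with polynomial lower bounds.

Every moderate family on $M_7$ agrees on $M$ with a Gevrey family, up to a negligible one. To see this, cut off near $\rho=\pm7$ and truncate the Fourier series at frequency $\varepsilon^{-C-1}$. A fixed Gevrey cutoff restores compact support where needed.

We make this replacement for $X$ and for the coefficients in Proposition 6. We then define $G$, $U$, $e$ and $B$ using the new $X$. All conclusions remain valid modulo negligible families.

## 6. Pulses

**From now on identities are exact unless stated otherwise.** Let $N$ be an integer comparable to a large power of $1/\varepsilon$. In §§6–7, $O(x)$ means a bound $\varepsilon^{-C}x$ in the Hölder space $C^{3/2}(M)$, with **$C$ independent of the exponent of $N$**. Logarithms of $N$ are absorbed in this notation.

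### 6.1 The shear and the waves

We use two kinds of pulses. Each pulse $j$ has a time $t_j$, a covector $\mathsf k_j$ and a shear rate $S_j$.

* *First kind.* Divide $[0,T]$ into $N$ equal slots. At each midpoint place two pulses, with $\mathsf k=dy^1,dy^2$ and $S=N^2$. Put $\epsilon_j=N^{-1}$.
* *Second kind.* Divide $[0,T]$ into $N^3$ equal slots. At each midpoint place three pulses, with $\mathsf k=dy^1,dy^2,dy^1+dy^2$ and $S=N^{17}$. Put $\epsilon_j=N^{-14}$.

Take rescaled translates $f_j(\vartheta)$ of one Gevrey function of mean zero. Choose them with disjoint supports of length $N^{-21}$, and with $f_j=1$ on a subinterval $\mathcal I_j$. Define $\tilde P$ by
$$\partial_\vartheta\tilde P\cdot dy=\chi_1(\rho)\sum_j(S_j\mathsf k_j-\sigma_0)f_j(\vartheta),$$
where $\chi_1$ is a Gevrey cutoff, equal to one on $[-3,3]$ and supported in $[-4,4]$. Then
$$\int\sup_\rho|\partial_\vartheta\tilde P|\,d\vartheta\le C/N.\tag{17}$$
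Write $B'=\partial_\vartheta B$. On $M_3\times\mathcal I_j$ it equals the form $B_j'$ defined by $(B_j')^\rho=0$ and $\sigma_0+(B_j')_T=S_j\mathsf k_j$.

Fix a pulse and drop its index. Call a covector $\eta(t)$ *convected* if
$$\partial_t\eta+(B'\cdot\eta)n=0.$$
Then $\eta_T$ is constant, so this equation is solved by one integration. The covector $n$ is convected.

Let $\xi$ be convected with $\xi(t_j)=\mathsf k$. Let $\mathsf k^\perp$ be a tangential unit covector orthogonal to $\mathsf k$ for $g(t_j)$. Let $\eta$ be convected with $\eta_T=\mathsf k^\perp$ and $\eta^\rho(t_j)=0$. Define $w^1$ and $w^2$ as the projections of $n$ and $\eta$ orthogonally to $\xi$. Both satisfy
$$\partial_tw+(B'\cdot w)n\in\mathbb R\xi,\qquad\xi\cdot w=0.\tag{18}$$

A symmetric tensor $R$ is determined by $Rn=(R^{\rho\rho},(Rn)_T)$ and its tangential restriction $R_{TT}$. Tangential tensors $Q$ are extended by $Qn=0$. For $R=w^1\otimes w^1$, $2w^1\odot w^2$ and $w^2\otimes w^2$, define respectively $\Sigma^{11}$, $\Sigma^{12}$ and $\Sigma^{22}$ as
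$$R+2B'_T\odot\int_0^t(Rn)_T\,dt'.\tag{19}$$
The second term accounts for the reaction of the shear to the wave, as §8 will show. Each $\Sigma$ satisfies the energy identity
$$\mathcal E(\Sigma):=\partial_t\operatorname{tr}\Sigma+\dot G:\Sigma=0.\tag{20}$$
Indeed, (18) gives $\mathcal E(w\otimes w)=2w\cdot\partial_tw=-2(B'\cdot w)w^\rho$, while $\mathcal E(Q)=g^{-1}:\partial_tQ_{TT}$ for tangential $Q$.

**Lemma 7.** *Let $\Theta=1+S|t-t_j|$ and $H=\mathbf 1_{t>t_j}$. There are functions $\kappa_1,\kappa_2>0$ on $M$, with $\kappa_i^{\pm1}=O(1)$, such that up to errors $O(\Theta^{-1}+\epsilon_j)$,*
$$S\int_0^t\Sigma^{11}n=(\kappa_1,0)H,\qquad S\int_0^t\Sigma^{12}n=(0,\kappa_2\mathsf k^\perp)H,$$
$$\Sigma^{11}=0,\qquad\Sigma^{12}=2\kappa_2\,\mathsf k\odot\mathsf k^\perp H.$$
*Moreover $\Sigma^{22}n=O(1/S)$ and $\Sigma^{22}=O(1)$.*

*Proof.* Put $\tau=|t-t_j|$. We have
$$\xi=\mathsf k-n\int_{t_j}^tg^{-1}(S\mathsf k-\sigma_0,\mathsf k)\,dt',$$
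so $\xi=O(\Theta)$ and $|\xi|^{-2}=O(\Theta^{-2})$. Also $g^{-1}(\mathsf k,\mathsf k^\perp)=O(\tau)$, and hence $\eta^\rho=O(\tau\Theta)$. The projections are
$$w^1_T=-\frac{\xi^\rho}{|\xi|^2}\mathsf k,\qquad(w^1)^\rho=\frac{|n|^2|\mathsf k|_g^2}{|\xi|^2},\qquad w^2_T=\mathsf k^\perp+O(\tau),$$
$$(w^2)^\rho=\frac{\eta^\rho|\mathsf k|_g^2-g^{-1}(\mathsf k,\mathsf k^\perp)\xi^\rho}{|\xi|^2}=O(\tau/\Theta).$$
These give the bounds for $\Sigma^{22}$.

Now freeze the metric at $t_j$ and omit $\sigma_0$. This changes $\Sigma^{11}n$ and $\Sigma^{12}n$ by $O(\tau\Theta^{-2})$, whose time integral is $O(S^{-2})$. In the frozen problem put $x=\xi^\rho/(|n||\mathsf k|_g)$. Then
$$\frac{dx}{dt}=-S|n||\mathsf k|_g,\qquad (w^1)^\rho=\frac{|n|^2}{1+x^2},$$
and $w^1_T$ is odd in $x$. Integration gives the first two formulas, with
$$\kappa_1=\frac{\pi|n|^3}{2|\mathsf k|_g},\qquad\kappa_2=\frac{\pi|n|}{|\mathsf k|_g}.$$
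The tails contribute $O(\Theta^{-1}+(St_j)^{-1})$, and $(St_j)^{-1}=O(\epsilon_j)$. The other two formulas follow from (19) and $w^1=O(\Theta^{-1})$. ∎

### 6.2 Producing a prescribed stress

A *control* $c$ consists of time-independent data on $M$: a tangential symmetric tensor $Q_0$, and functions $c^j_{11},c^j_{12},c^j_{22}$ for each pulse. Its stress is
$$\Sigma[c]=Q_0+\sum_j\big(c_{11}^j\Sigma_j^{11}+c_{12}^j\Sigma_j^{12}+c_{22}^j\Sigma_j^{22}\big).$$
Call $F$ *weakly small* if $\int_0^tF\,dt'=O(1/N)$ for all $t$. By integration by parts, this property survives multiplication by coefficients that are $O(1)$ together with their time derivative.

**Lemma 8.** *(a) There is a linear map $\bar R\mapsto(c,\pi)$, acting pointwise on $M$, such that $\Sigma[c]-\bar R-\pi G$ is weakly small whenever $\bar R=O(1)$ is symmetric and continuous in time. Its coefficients $(c_{11},c_{12},c_{22})$ are*
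$$(O(N),O(N),0)\ \text{ for the first kind},\qquad(0,O(N^2),0)\ \text{ for the second}.$$

*(b) There is a control $c_*$ such that $\Sigma[c_*]-\pi_*G$ is weakly small for some scalar $\pi_*$. Its coefficients are*
$$(c_{11},0,1)\ \text{ for the first kind},\qquad(N^{10},O(N^2),N^{-4})\ \text{ for the second},$$
*where $c_{11}>0$ and $(c_{11}/N)^{\pm1}=O(1)$.*

*Proof.* (a) We have $\mathcal E(\pi G)=3\partial_t\pi+\pi\,\partial_t\log\det G$. Remove the trace of $\bar R$ and use the integrating factor $(\det G)^{1/3}$. This gives $\pi=O(1)$ such that $\Xi=\bar R+\pi G$ satisfies $\mathcal E(\Xi)=0$.

*Normal components.* In each slot of the first kind, choose the two pulses so that
$$c_{11}\kappa_1=\frac S2\int_{\rm slot}\Xi^{\rho\rho}dt,\qquad\sum c_{12}\kappa_2\mathsf k^\perp=S\int_{\rm slot}(\Xi n)_T\,dt.$$
These coefficients are $O(N)$, so their total stress $\Sigma^{\rm I}$ is $O(N^2)$. Since $\sum_j(\Theta_j^{-1}+\epsilon_j)=O(1)$, Lemma 7 shows that $(\Sigma^{\rm I}-\Xi)n$ is weakly small.

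*Trace-free tangential components.* Number the slots of the second kind by $i$, and let $g_i$ be the metric at the midpoint. Let $\Xi_i$ be the $g_i$-trace-free part of the slot average of $(\Xi-\Sigma^{\rm I})_{TT}$. Define
$$Q_0=\tfrac12\operatorname{tr}(\Xi-\Sigma^{\rm I})(0)\,g(0),\qquad Q_i=\Xi_i+q_ig_i,\qquad q_i=\tfrac12\operatorname{tr}_{g_i}Q_{i-1}.$$
For $i\ge2$,
$$q_i=(\det g_{i-1}/\det g_i)^{1/2}\big(1+O(N^{-6})\big)q_{i-1}+O(N^{-1}).$$
The determinants telescope, so $Q_i=O(N^2)$.

The jump $Q_i-Q_{i-1}$ is $g_i$-trace-free. The three tensors $\mathsf k\otimes\mathsf k$ span all symmetric tangential tensors. Hence the three tensors $\mathsf k\odot\mathsf k^\perp$ span the trace-free ones, with an $O(1)$ least-squares inverse. Choose $c_{12}=O(N^2)$ with
$$\sum2c_{12}\kappa_2\,\mathsf k\odot\mathsf k^\perp=Q_i-Q_{i-1}.$$
By Lemma 7, $Q_0$ plus the stress of these pulses is the step function with values $Q_i$, up to an error whose time integral and initial value are $O(N^{-9})$.

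Put $F=\Sigma[c]-\Xi$. The averaging errors are $O(N^2N^{-3})$. So $Fn$ and the trace-free part of $F_{TT}$ are weakly small, and $\operatorname{tr}F(0)=O(1/N)$.

*The trace.* We can therefore write $F=\frac12(\operatorname{tr}F)g+F'$ with $F'$ weakly small. By (20), $\mathcal E(F)=0$, which reads
$$\partial_t\big(\sqrt{\det g}\,\operatorname{tr}F\big)=-\sqrt{\det g}\;\dot G:F'.$$
Hence $\operatorname{tr}F=O(1/N)$, and $F$ is weakly small.

(b) Repeat the construction with $\Xi=(\det G)^{-1/3}G$. For the first kind it gives $c_{12}=0$ and the stated bounds on $c_{11}$. Add $c_{22}=1$ to these pulses before defining $\Sigma^{\rm I}$. This changes $\Sigma^{\rm I}n$ by $O(N/N^2)$, and $\Sigma^{\rm I}$ by $O(N)$.

For the second kind, add $c_{11}=N^{10}$ and $c_{22}=N^{-4}$. The time integral and initial value of the added stress are $O(N^{3+10-14}+N^{3-4})=O(1/N)$. The trace argument is unchanged. ∎

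## 7. Controlling the mean flow

The linearization of (16) in $\beta_0$, with $e$ omitted, is
$$\mathcal L\beta=\partial_t\beta+i_{\mathbb P\beta}\Omega.$$
Norms in this section are uniform in time.

We need one standard estimate. Let $K$ be homogeneous of degree $-2$ and analytic away from zero, possibly multiplied by a Gevrey cutoff. In label coordinates $\mathsf x$, with increment $\mathsf z$, its kernel near the diagonal has the form
$$|\mathsf z|^{-2}F(\mathsf x,\mathsf z,\mathsf z/|\mathsf z|)$$
with $F$ Gevrey. By the Schauder estimate for such kernels, convolution with $K$ maps compactly supported $C^{1/2}$ functions to $C^{3/2}(M)$. Its norm is bounded by finitely many derivatives of the kernel factors, hence by $\varepsilon^{-C}$.

A commutator with a label derivative differentiates the kernel at fixed $\mathsf z$. So iterated commutators satisfy Gevrey bounds in the same operator norm. The same conclusions follow for $\mathbb P$ on $C^{1/2}$.

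Let $\mathfrak m(f)\in\mathbb R^6$ be the integrals of $f$ against a fixed basis of Killing fields of $\mathbb R^3$. These are its total force and torque.

**Lemma 9.** *If $f$ is supported in $M_1$ and $\mathfrak m(f)=0$, then $f=\operatorname{div}\bar R$ for a symmetric $\bar R$ supported in $M_2$. The tensor $\bar R$ is linear in $f$, and $\|\bar R\|_{C^{3/2}}\le\varepsilon^{-C}\|f\|_{C^{1/2}}$.*

*Proof.* Work in $\mathbb R^3$. Cut off the fundamental solution of $\Delta^2$ at a radius $\varepsilon^C$ smaller than the distance from $X(M_1)$ to $\partial X(M_2)$. This gives $\delta_0=\Delta^2h_0+k_0$, with $h_0$ and $k_0$ supported in that ball and $k_0$ Gevrey. For $v=h_0*f$,
$$\Delta^2v=\operatorname{div}\big(\Delta(\nabla v+\nabla v^T)-\nabla^2\operatorname{div}v\big).$$
The tensor on the right obeys the required bound, by the kernel estimate above.

The Cesàro–Volterra formula expresses a test field as a Killing field plus a path integral of its symmetric gradient and the first derivatives of that gradient. Use the images under $X$ of straight label paths in $M_1$ from a fixed point, and integrate against $f$. The Killing field drops out, since $\mathfrak m(f)=0$.

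Thus $f=\operatorname{div}R_1$, where $R_1$ is a symmetric distribution of order one, supported in $X(M_1)$, of norm at most $\varepsilon^{-C}\|f\|_\infty$. The remaining term is $k_0*f=\operatorname{div}(k_0*R_1)$, and $k_0*R_1$ satisfies Gevrey bounds proportional to $\|f\|_\infty$. ∎

**Proposition 10.** *Let the exponent of $N$ be large. For $f$ supported in $M_1$, the equation*
$$\mathcal L\beta+\operatorname{div}\Sigma[c]+dq=f\tag{21}$$
*has a solution supported in $M_2$, linear in $f$ and with polynomial bounds. The control is obtained from Lemma 8(a), for a tensor with $\|\bar R\|_{C^{3/2}}\le\varepsilon^{-C}\|f\|_{C^{1/2}}$. For any compactly supported $f$, (21) is also solvable with polynomial bounds, with $\beta$ compactly supported and $c$ supported in $M_2$.*

*Proof.* The linearized Euler nonlinearity is the divergence of a symmetric tensor that decays like $|x|^{-6}$. It therefore has no force or torque. By (15), $\mathfrak m(\mathcal L\beta)-\frac d{dt}\mathfrak m(\beta)$ is negligible for moderate $\beta$.

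Cut off the Killing fields and invert their Gram matrix. This gives forms $\psi_1,\dots,\psi_6=O(1)$, supported in $M_1$, whose moments are the standard basis. For $\beta_1=\sum x_i(t)\psi_i$,
$$\mathfrak m(\mathcal L\beta_1)=\dot x+\mathsf Nx,$$
where the matrix $\mathsf N$ is negligible. Solve $\mathfrak m(\mathcal L\beta_1)=\mathfrak m(f)$ with $x(0)=0$.

Lemma 9 gives $f-\mathcal L\beta_1=\operatorname{div}\bar R$. Lemma 8 gives
$$\Sigma[c]=\bar R+\pi G+\partial_tZ,\qquad Z(0)=0,\qquad Z=O(N^{-1}\|f\|_{C^{1/2}}).$$
Put
$$\beta_2=-\int_0^t\operatorname{div}\partial_tZ\,dt'=-\operatorname{div}Z+\int_0^t[\partial_t,\operatorname{div}]Z\,dt'.$$
Then
$$\mathcal L(\beta_1+\beta_2)+\operatorname{div}\Sigma[c]-d\pi=f+i_{\mathbb P\beta_2}\Omega.$$
The last term is supported in $M_1$, and its $C^{1/2}$ norm is at most $\varepsilon^{-C}N^{-1}\|f\|_{C^{1/2}}$. A Neumann series removes it.

For general $f$, first take $\beta=\int_0^tf\,dt'$. The remaining source is supported in $\operatorname{supp}\Omega\subset M_1$. ∎

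**We now fix $N$**, so large that each of the finitely many bounds $O(1/N)$ used in this paper is at most $\varepsilon$.

## 8. An exponentially accurate solution

### 8.1 Norms

Choose a power $K\ge\varepsilon^{-1}$ of $1/\varepsilon$ that exceeds $\|\nabla U\|_\infty+\||n||B'|\|_\infty+1$. Let $m$ be the least multiple of four with $m\ge K^2$. For $j\le m$ put
$$\|f\|_j=\sum_{|\alpha|\le j}\frac{r^{|\alpha|}}{\alpha!}\sup_t\|\partial^\alpha f\|_{C^{1/2}}.$$
These are algebra norms, and $\|\partial f\|_{j-1}\le(m/r)\|f\|_j$. Define the analogous norms based on $C^{3/2}$.

For a Gevrey family, the terms with $\alpha\ne0$ sum to at most $\Lambda\sum_{\alpha\ne0}(r\Lambda m)^{|\alpha|}$. Taking $r$ to be a high power of $\varepsilon$ makes this smaller than any prescribed power of $\varepsilon$. If $r\Lambda m\le\varepsilon$, splitting the sum at an arbitrary fixed order shows that a negligible Gevrey family has $\|f\|_m=O(\varepsilon^\infty)$.

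Before the final Neumann series, the operators of §§6–7 are built from Gevrey multipliers, derivatives, time integrals and evaluations, and the convolutions of §7. Each either has Gevrey commutator bounds or maps bounded functions to Gevrey functions. By Leibniz's rule, its norm for $\|\cdot\|_j$ exceeds its Hölder operator norm by at most a sum of the same form.

Fix $r$, a power of $\varepsilon$, so small that **Lemma 8 and Proposition 10 hold with the same bounds in all these norms, for $j\le m$**. None of $N,K,m,r$ depends on $\lambda$.

### 8.2 The profile equations

Let $\lambda$ be an integer. Write $\mathbb P\beta^a+b^a=\lambda^{-1}B+\lambda^{-2}v_2+\cdots$. On $M_3\times\mathcal I_j$ define $\Phi=\mathsf k_j\cdot y+\lambda^{-1}\Phi_1+\lambda^{-2}\Phi_2$ by
$$\partial_t\Phi_1=-B\cdot\mathsf k_j,\qquad\partial_t\Phi_2=-v_2\cdot\xi-B\cdot d\Phi_1,\qquad\Phi_i(t_j)=0.$$
In this formula $d$ acts only on labels. The total differential of $\Phi$ is $\xi+O(\lambda^{-1})$, and $\Phi$ is transported by $\mathbb P\beta^a+b^a$ up to $O(\lambda^{-3})$.

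Introduce the second fast variable $\varphi=\lambda^2\Phi\in\mathbb T$. In (16), with the viscous terms, take
$$\beta_0=\beta^a+\lambda^{-6}\beta,\qquad b=b_1+b_2,\qquad b_1=b^a+\lambda^{-5}v,\qquad b_2=\lambda^{-3}w.$$
Add the pressure $\pi^a+\lambda^{-5}q_2+\lambda^{-6}(q_1+q_0)$. The unknown $\mathbf z$ consists of three compactly supported pairs:

* $(w,q_2)$, of mean zero in $\varphi$ and supported in $M_3\times\bigcup_j\mathcal I_j$;
* $(v,q_1)$, independent of $\varphi$ and of mean zero in $\vartheta$;
* $(\beta,q_0)$, independent of both fast variables.

Split the momentum equation into the corresponding three parts, and multiply them by $\lambda^3,\lambda^5,\lambda^6$. In doing so, write the averages $\langle\nabla_{b_2}b_2\rangle_\varphi$ and $\langle\nabla_{b_1}b_1\rangle_\vartheta$ in divergence form. This changes the equation only by terms containing $\operatorname{div}b_i$. Impose also $\lambda\operatorname{div}b_2=0$ and $\lambda^4\operatorname{div}b_1=0$.

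The resulting system has the form
$$\mathcal F(\mathbf z)=\mathcal F_0(\mathbf z)+\lambda^{-1}\mathcal F_1(\mathbf z)=0.$$
With $R=\langle w\otimes w\rangle_\varphi$, the limit system $\mathcal F_0=0$ is
$$\partial_tw+i_w\Omega+w^\rho B'+\xi\,\partial_\varphi q_2=0,\qquad\partial_\varphi(\xi\cdot w)=0,\tag{22}$$
$$\partial_tv+i_v\Omega+v^\rho B'-\langle v^\rho B'\rangle+\partial_\vartheta(Rn)+n\,\partial_\vartheta q_1=0,\qquad\partial_\vartheta v^\rho=0,\tag{23}$$
$$\mathcal L\beta+\operatorname{div}\langle R+2B\odot v\rangle+dq_0=0.\tag{24}$$

All other terms carry a factor $\lambda^{-1}$, for the following reasons.

* Transport by $\mathbb P\beta^a+b^a$ does so because $B^\rho=0$ and by the choice of $\Phi$.
* The self-interaction of $w$ in (22) carries $\lambda^{-3}\lambda^2$.
* The action of $\mathbb P\beta$ on the shear in (23) carries $\lambda^5\lambda^{-6}$.
* The residual of Proposition 6 carries at most $\lambda^6\lambda^{-7}$.

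The remaining interactions, and slow derivatives of the pressures or in the divergence constraints, gain at least one power directly. Negligible coefficients and viscous terms are multiplied by bounded powers of $\lambda$. They are harmless if $\lambda$ is comparable to a fixed power of $1/\varepsilon$ and $m_0$ is then taken large.

Include one time derivative in the norms of $w,v,\beta$ and of the two divergence equations. Then $\mathcal F_0$ and $\mathcal F_1$ are polynomial maps of degree at most two. They respect the stated supports, lose at most two spatial derivatives, and lose no time derivative. Their bounds are powers of $1/\varepsilon$ **independent of $\lambda$**.

**Lemma 11.** *The limit system has a solution $\mathbf z_*$, polynomially bounded in $\|\cdot\|_{m-2}$. The operator $D\mathcal F_0(\mathbf z_*)$ has a polynomially bounded right inverse $\mathcal G$ that loses at most two derivatives.*

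*Proof.* On the support of pulse $j$ we have $\Omega+n\wedge B'=S\,n\wedge\xi$. Hence
$$i_w\Omega+w^\rho B'=(B'\cdot w)n+S\big(w^\rho\xi-(\xi\cdot w)n\big).\tag{25}$$
So (22) is equivalent to (18).

Choose Gevrey bumps $a_j(\vartheta)$ supported in $\mathcal I_j$, with $\langle a_j^2\rangle=1$. Choose a Gevrey cutoff $\chi(\rho)$, equal to one on $M_2$ and supported in $M_3$. For any functions $x_1^j,x_2^j,x_3^j$ on $M$, equation (22) is solved by
$$w=\sqrt2\,\chi\sum_ja_j\big[(x_1^jw_j^1+x_2^jw_j^2)\cos\varphi+x_3^jw_j^2\sin\varphi\big].\tag{26}$$
Equation (23) is then solved, for a suitable $q_1$, by
$$v^\rho=0,\qquad v_T=-\partial_\vartheta\Big(\int_0^t(Rn)_T\,dt'+\chi^2\sum_ja_j^2r_j\Big),$$
where the $r_j$ are arbitrary time-independent tangential covectors. Two pulses with independent $(B_j')_T$ suffice to make $\sum2(B'_j)_T\odot r_j$ any prescribed $Q_0$. Integration by parts in $\vartheta$ now gives
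$$\langle R+2B\odot v\rangle=\chi^2\Sigma[c],\qquad(c_{11},c_{12},c_{22})=(x_1^2,\ x_1x_2,\ x_2^2+x_3^2).\tag{27}$$

*The solution.* By Lemma 8(b), $\Sigma[c_*]=\pi_*G+\partial_tZ_*$ with $Z_*=O(1/N)$. Take $q_0=-\chi^2\pi_*$ and $\beta=-\int_0^t\operatorname{div}(\chi^2\partial_tZ_*)\,dt'$. The residual in (24) is $i_{\mathbb P\beta}\Omega$. It is supported in $M_1$ and has norm at most $\varepsilon^{-C}/N$.

Proposition 10 removes this residual with a control $c'$ supported where $\chi=1$. Its coefficients are $O(1)$ for the first kind and $O(N)$ for the second. For $c=c_*+c'$ and every pulse, Lemma 8 gives, in the algebra norm,
$$c'_{11}/c_{*,11}=O(1/N),\qquad c'_{22}=0,\qquad c_{12}^2/(c_{11}c_{22})=O(1/N).$$
The binomial series therefore defines
$$x_1=c_{11}^{1/2},\qquad x_2=c_{12}/x_1,\qquad x_3=(c_{22}-x_2^2)^{1/2}.$$
These functions, together with $1/x_1$ and $1/x_3$, are polynomially bounded. This gives $\mathbf z_*$.

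*The right inverse.* First solve (22) with sources. The constraint gives $\xi\cdot w$. By (25), the momentum equation is then the inhomogeneous convection equation modulo $\xi$, which is solved by two time integrations. Add a multiple of $\xi$ to meet the constraint, and absorb all multiples of $\xi$ into $q_2$.

Next solve the linearization of (23). The constraint gives $v^\rho$, a time integration gives $v_T$, and the remaining component gives $q_1$.

Finally, solve the resulting equation (21) by Proposition 10. The map $x\mapsto c$ in (27) has Jacobian determinant $4x_1^2x_3$. So the required control is produced by a variation of the $x^j$ and $r_j$. This variation adds a homogeneous solution of the linearized equations (22)–(23). ∎

### 8.3 Iteration

Set $\mathbf z_0=\mathbf z_*$, $f_i=\mathcal F(\mathbf z_i)$ and $\mathbf z_{i+1}=\mathbf z_i-\mathcal Gf_i$. Since $\mathcal F$ is quadratic,
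$$f_{i+1}=\big(D\mathcal F_0(\mathbf z_*)-D\mathcal F(\mathbf z_i)\big)\mathcal Gf_i+\tfrac12D^2\mathcal F[\mathcal Gf_i,\mathcal Gf_i].$$
Hence there is a power $\Lambda$ of $1/\varepsilon$, independent of $\lambda$, such that $\|f_0\|_{m-4}\le\Lambda/\lambda$ and, for $4\le j\le m-4$,
$$\|f_{i+1}\|_{j-4}\le\Lambda\big(\lambda^{-1}+\|\mathbf z_i-\mathbf z_*\|_j+\|f_i\|_j\big)\|f_i\|_j.$$
Enlarge $\Lambda$ so that it also dominates $r^{-8}$ and all earlier polynomial bounds. Take $\lambda=\lceil\Lambda^{20}\rceil$. Induction gives
$$\|f_i\|_{m-4-4i}\le\Lambda\lambda^{-1-i/2},\qquad\|\mathbf z_i-\mathbf z_*\|_{m-4-4i}\le2\Lambda^2/\lambda.$$

Stop at $i=m/4-3$, and substitute $\vartheta=\lambda\rho$ and $\varphi=\lambda^2\Phi$. A fixed number of derivatives costs a fixed power of $\lambda$. So the momentum residual in $C_tH^4$, and $\operatorname{div}b$ in $C^1_tH^4$, are at most $\lambda^{C-m/8}$.

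Put $u^a=U+\mathbb P\beta_0+\mathbb Pb$. This field is divergence free, and its curl is supported in $X(M_5)$. Since $\log\lambda\to\infty$, it solves the equations with a force of size at most $e^{-m}$ in $H^2$. Moreover
$$\|\nabla u^a\|_\infty\le K,\qquad\|u^a\|_{H^4}\le\lambda^C,\qquad\|u^a-U\|_{L^2\cap L^\infty}\le\lambda^{-1/2},\tag{28}$$
$$\|\operatorname{curl}(u^a-U)-n\times B'\|_\infty\le\lambda^{-1/2}.\tag{29}$$
Indeed, every contribution to $\nabla(u^a-U)$ other than $n\otimes B'$ carries a negative power of $\lambda$. This is why $K$ could be fixed before $m$.

## 9. Proof of the theorem

Mollify $u^a(0)$ at a scale so small that it changes by at most $e^{-m}$ in $H^3$ and its curl stays in $X(0,M_{11/2})$. Let $u$ be the smooth solution with this initial value.

By the classical local theory [17, Ch. 3], for every $\nu\ge0$ the solution stays smooth while $\int\|\nabla u\|_\infty dt$ is finite, and
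$$\|u(t)\|_{H^3}\le\|u(0)\|_{H^3}\exp\Big(C\int_0^t\|\nabla u\|_\infty dt'\Big).$$
As long as $\|\nabla(u-u^a)\|_\infty\le1$, this bound and the $L^2$ energy estimate give
$$\|u-u^a\|_{L^2}\le Ce^{KT-m},\qquad\|u-u^a\|_{H^3}\le\lambda^Ce^{CKT}.$$
Now $\|f\|_{W^{1,\infty}}\le C\|f\|_{L^2}^{1/6}\|f\|_{H^3}^{5/6}$, while $m\ge K^2$ and $\log\lambda=O(\ell)$. Therefore
$$\|u-u^a\|_{W^{1,\infty}}\le e^{-m/10}.\tag{30}$$
By continuity, $u$ exists and satisfies (30) on $[0,T]$.

The difference of the vorticities solves the linear vorticity equation with velocity $u$. Its source and initial value are supported in $X(M)$ and have $L^1$ norm at most $\lambda^Ce^{-m/10}$. Gronwall's lemma gives
$$\|\operatorname{curl}(u-u^a)\|_{L^1}\le e^{-m/20}.\tag{31}$$

*Statement 1.* The shell $X(t,M)$ lies at distance $\varepsilon(1+o(1))$ from $\gamma(t)$. So (31) proves the viscous assertion. For $\nu=0$, vorticity is transported by $u$. By (15), (28) and (30), the label $\rho$ changes by $o(1)$ along trajectories in the shell. The support therefore stays in $X(t,M)$.

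*Statement 2.* By (17), (29) and (31), $\|\operatorname{curl}(u-U)\|_{L^1}\le C\varepsilon$. In the coordinates of (13),
$$\operatorname{curl}U\,dx=\mu p_\rho\big(\partial_\theta A^1\,Y_s-\partial_sA^1\,Y_\theta\big)\,d\theta\,ds\,d\rho=\mu p_\rho(\gamma_s+\mathcal S^1)\,d\theta\,ds\,d\rho,$$
up to the negligible change of $X$ in §5. Since $|Y-\gamma|\le2\varepsilon$ and $\int p_\rho\,d\rho=1$, statement 2 follows.

*Statement 3.* By (28) and the $L^2$ estimate, it suffices to compute
$$\frac12\int|U|^2dx=\frac1{8\pi}\iint\frac{\operatorname{curl}U(x)\cdot\operatorname{curl}U(x')}{|x-x'|}\,dx\,dx'.$$
We have $|Y-Y'|\ge c(|s-s'|+\varepsilon|\theta-\theta'|)$. So the region $|s-s'|\le\varepsilon\ell$ contributes at most $C\mu^2\log\ell$. Elsewhere $|Y-Y'|=(1+o(1))|\gamma-\gamma'|$, and the contribution is $(1+o(1))(2\pi\mu)^2L\ell/4\pi$.

*Statement 4.* This is the $e^{\pm i\theta}$ component of (8), combined with Proposition 3 and (3). The bound on $\gamma-\gamma_0$ follows from Lemma 1 and Proposition 3.

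Undoing the rescaling of §2 completes the proof. ∎
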